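\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal K}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

\title[Cubic Schr\"odinger systems without gauge invariance]{Global well-posedness and scattering for cubic Schr\"odinger systems without gauge invariance in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

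\begin{abstract}
We prove global well-posedness and scattering in $\dot H^1(\R^4)$ for every Schr\"odinger system with positive dispersion coefficients whose nonlinearity is the gradient of a real quartic form. The result holds for all data if the form is non-negative, and for all data below the ground state otherwise. We assume no symmetry of the data, and neither gauge nor Galilean invariance of the system. In particular, there need not be a conserved mass.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{nls}
\begin{cases}
iu_t+A\Delta u=F(u)\\
u(0)=u_0\in\dot H^1_x(\R^4;\C^n).
\end{cases}
\end{equation}
Here $A=\operatorname{diag}(a_1,\dots,a_n)$ has positive entries and $F=\nabla G$, where $G$ is an arbitrary real homogeneous polynomial of degree four on $\C^n=\R^{2n}$. The gradient refers to the real inner product $z\cdot z'=\Re\sum\bar z_jz_j'$.

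The flow conserves the energy
$$
E(u):=\tfrac12K(u)+\int_{\R^4}G(u)\,dx,\qquad\text{where}\quad K(u):=\|\nabla A^{1/2}u\|_{L^2_x}^2.
$$
Both the system and its energy are unchanged by the rescaling $u\mapsto\mu u(\mu^2t,\mu x)$, so the problem is energy-critical. Momentum is conserved as well. In general, $G$ is not invariant under any rotation of the phases, and no mass is conserved.

\begin{definition}[Solution]
A \emph{solution} on an interval $I$ is a function that belongs to $C_t\dot H^1_x\cap L^6_{t,x}$ on each compact subinterval of $I$ and satisfies \eqref{nls} in Duhamel form. It is \emph{maximal} if it has no proper extension, and \emph{global} if $I=\R$.
\end{definition}

To describe the threshold, put
$$
\gamma:=\max\bigl\{-4G(z):|A^{1/2}z|\le1\bigr\},\qquad K_*:=\frac{32\pi^2}{3\gamma},\qquad E_*:=\frac{K_*}4.
$$
If $G\ge0$, then $\gamma=0$ and we set $K_*=E_*=\infty$.

\begin{theorem}[Global well-posedness and scattering]\label{T:main}
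Suppose that $u_0\in\dot H^1_x$ satisfies
\begin{equation}\label{well}
K(u_0)<K_*\quad\text{and}\quad E(u_0)<E_*.
\end{equation}
Then \eqref{nls} has a unique global solution, and
$$
\int_\R\int_{\R^4}|u(t,x)|^6\,dx\,dt\le C\bigl(E(u_0)\bigr).
$$
Moreover, there are $u_\pm\in\dot H^1_x$ such that $\|u(t)-e^{itA\Delta}u_\pm\|_{\dot H^1_x}\to0$ as $t\to\pm\infty$.
\end{theorem}

For $G\ge0$ the hypothesis \eqref{well} is vacuous. Otherwise it is sharp. Indeed, let $z_*$ attain the maximum defining $\gamma$, so that $F(z_*)=-\gamma Az_*$, and let $W=(1+|x|^2/8)^{-1}$. Then $\gamma^{-1/2}Wz_*$ is a static solution with $K=K_*$ and $E=E_*$.

For the scalar defocusing equation, $F(u)=|u|^2u$, Theorem~\ref{T:main} is due to Ryckman and Visan \cite{RV}, who followed the three-dimensional work of Colliander, Keel, Staffilani, Takaoka, and Tao \cite{CKSTT}. Visan \cite{Visan} later gave a shorter proof. The scalar focusing equation was treated by Kenig and Merle \cite{KM} for radial data, by Killip and Visan \cite{KV:focusing} in dimensions five and higher, and by Dodson \cite{Dodson:4d} in dimension four. Su and Zhao announce the three-dimensional case in \cite{SZ}. The papers \cite{RV,Dodson:4d} are the closest predecessors of Theorem~\ref{T:main}. For recent work on mass-critical Hamiltonian systems, see \cite{Wang}.

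The proofs in \cite{CKSTT,Dodson:4d,KV:focusing,RV,Visan} depend on the mass in two ways. Its conservation prevents a minimal counterexample from escaping to high frequencies. In addition, the mass current equals the momentum density, which reflects Galilean invariance. This identity underlies both the interaction Morawetz inequality and the control of the center of mass. Neither fact is available for \eqref{nls}. Already the loss of the second is a serious obstacle; for example, scattering for quadratic systems without mass resonance is proved in \cite{IKN} under a radial assumption.

Let us give two examples. The cubic system describing third-harmonic generation (see \cite{OP}) is, without its detuning terms,
$$
\begin{cases}
iu_t+\Delta u+\bigl(\tfrac19|u|^2+2|w|^2\bigr)u+\tfrac13\bar u^2w=0\\
i\sigma w_t+\Delta w+\bigl(9|w|^2+2|u|^2\bigr)w+\tfrac19u^3=0.
\end{cases}
$$
It is Galilean invariant only for $\sigma=3$. Theorem~\ref{T:main}, applied to $(u,\sqrt\sigma w)$, gives the sharp scattering threshold for every $\sigma>0$. The second example, which has no gauge invariance, is the energy-critical Boussinesq equation
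\begin{equation}\label{bq}
q_{tt}-\Delta q+\Delta^2q=\pm\Delta(q^3).
\end{equation}
In terms of $u=q+i(-\Delta)^{-1}q_t$, this is \eqref{nls} with $A=1$ and $G=\pm\frac14(\Re u)^4$, together with the extra term $\Re u$ on the right-hand side. See \cite{CGS} for earlier results on generalized Boussinesq equations with small or radial data.

\begin{corollary}[The Boussinesq equation]\label{C:bq}
With the plus sign, \eqref{bq} is globally well-posed for $(q,q_t)\in H^1(\R^4)\times\dot H^{-1}(\R^4)$. With the minus sign, the same holds for data with $K(u)<32\pi^2/3$ and $E(u)+\frac12\|q\|_{L^2_x}^2<8\pi^2/3$.
\end{corollary}

Our argument does not settle the analogous quintic problem in three dimensions. There, the logarithm in Lemma~\ref{L:mass} below becomes a power, which we cannot overcome.

\subsection{Outline of the proof}

We argue by contradiction, following the concentration-compactness method of \cite{KM}.

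\begin{definition}[Almost periodicity]\label{D:ap}
A non-zero maximal solution $u:I\times\R^4\to\C^n$ obeying \eqref{well} is \emph{almost periodic} if there are functions $N:I\to(0,\infty)$ and $x:I\to\R^4$ such that
$$
\bigl\{N(t)^{-1}u\bigl(t,x(t)+N(t)^{-1}\,\cdot\,\bigr):t\in I\bigr\}
$$
has compact closure $\cK$ in $\dot H^1_x$.
\end{definition}

\begin{theorem}[Two scenarios]\label{T:enemies}
If Theorem~\ref{T:main} is false, then some system of the form \eqref{nls} has an almost periodic solution of one of the following types:
\begin{enumerate}
\item \emph{self-similar:} $I=(0,\infty)$, $N(t)=t^{-1/2}$, and $x(t)=0$;
\item \emph{quasi-soliton:} $N(t)\ge1$ for all $t\in I$.
\end{enumerate}
\end{theorem}

In the second case we allow $I$ to have finite endpoints and $N(t)$ to be unbounded. In particular, there is no bound on the speed of $x(t)$. Theorem~\ref{T:enemies} is proved in Section~\ref{S:reduction}.

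A self-similar solution has $\|u(t)\|_{L^2_x}^2\sim t$, which is no longer a contradiction. In Section~\ref{S:LTS} we show that such a solution is smooth, using a long-time Strichartz estimate of the kind developed in \cite{Dodson:mass,Visan}. In Section~\ref{S:ss} we prove that it decays rapidly in space, and then eliminate it with a Carleman inequality.

Quasi-solitons are excluded in Section~\ref{S:qs}, by means of two observations. First, under \eqref{well} the virial is positive even if one spatial direction is omitted (Lemma~\ref{L:coercive}). As a result, the one-particle Morawetz inequality of Lin and Strauss \cite{LS} applies to quasi-solitons whatever the sign of $G$. Second, this inequality can be used at many centers simultaneously, and the truncation errors then add up to a single copy of the energy. This limits the number of places that $x(t)$ can visit, and so replaces a bound on its speed. Comparing with the inequality for one center, we find that long time averages of $1/N(t)$ decay logarithmically. A bootstrap then shows that $u$ is bounded in $L^2_x$, and one more application of the Morawetz inequality gives a contradiction.

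\section{Notation and useful lemmas}\label{S:notation}

We write $X\lesssim Y$ for $X\le CY$. Constants may depend on $A$ and $G$, and also on $\cK$ when an almost periodic solution is under discussion. We abbreviate $\|\cdot\|_{L^p_x}$ to $\|\cdot\|_p$ and put $\langle y\rangle=(1+|y|^2)^{1/2}$.

Fix a smooth, radial, radially non-increasing function $\varphi$ that equals one on $B(0,1)$ and vanishes outside $B(0,2)$. For $M\in2^\Z$, let $f_{\le M}=P_{\le M}f$ be defined by the Fourier multiplier $\varphi(\xi/M)$. Set $f_{>M}=f-f_{\le M}$ and $f_M=f_{\le M}-f_{\le M/2}$. We use Bernstein's inequalities and the dispersive bound $\|e^{itA\Delta}\|_{L^1\to L^\infty}\lesssim t^{-2}$ freely.

\begin{lemma}[Strichartz and local smoothing estimates]\label{L:Strichartz}
Let $ih_t+A\Delta h=e$ on an interval $J\ni t_0$. If $\frac1q+\frac2r=\frac1{\tilde q}+\frac2{\tilde r}=1$ and $q,\tilde q\ge2$, then
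$$
\|h\|_{L^q_tL^r_x}\lesssim\|h(t_0)\|_2+\|e\|_{L_t^{\tilde q'}L_x^{\tilde r'}}.
$$
If $h$ has Fourier support in $|\xi|\ge M$, then for every $R>0$,
\begin{equation}\label{smoothing}
\|h\|_{L^2_{t,x}(J\times B(0,R))}\lesssim(R/M)^{1/2}\bigl(\|h(t_0)\|_2+\|e\|_{L^{3/2}_{t,x}}\bigr).
\end{equation}
\end{lemma}

Both estimates are scalar ones, applied to each component. The first is in \cite{KT}. The second is in \cite{KPV} when $e=0$. The general case follows from the dual Strichartz estimate and the Christ--Kiselev lemma \cite{CK}, since $3/2<2$.

\begin{lemma}[Local theory]\label{L:local}
Every $u_0\in\dot H^1_x$ generates a unique maximal solution, which conserves energy. If its $L^6_{t,x}$ norm is finite near an endpoint of the lifespan, then that endpoint is infinite and the solution scatters there. For small data, $\|u\|_{L^6_{t,x}}\lesssim\|u_0\|_{\dot H^1_x}$.

Furthermore, suppose that $u$ and $\tilde u$ solve \eqref{nls} on $J\ni t_0$ with additional forcing terms $e$ and $\tilde e$, and that $\|\tilde u\|_{L^\infty_t\dot H^1_x\cap L^6_{t,x}}\le B$. If
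$$
\|u(t_0)-\tilde u(t_0)\|_{\dot H^1_x}+\|(\nabla e,\nabla\tilde e)\|_{L^{3/2}_{t,x}+L^1_tL^2_x}\le\eps\le\eps_0(B),
$$
then $\|u-\tilde u\|_{L^\infty_t\dot H^1_x\cap L^6_{t,x}}\lesssim_B\eps$.
\end{lemma}

\begin{proof}
Put $\|u\|_Y=\|u\|_{L^6_{t,x}}+\|\nabla u\|_{L^3_{t,x}}$. Since $F$ is a cubic form,
\begin{align*}
\|\nabla F(u)\|_{L^{3/2}_{t,x}}&\lesssim\|u\|_{L^6_{t,x}}^2\|u\|_Y,\\
\|\nabla[F(u)-F(\tilde u)]\|_{L^{3/2}_{t,x}}&\lesssim(\|u\|_Y+\|\tilde u\|_Y)^2\|u-\tilde u\|_Y.
\end{align*}
The claims follow by contraction and subdivision of the time interval, as in \cite[Section~3]{Clay}. The same estimates propagate $H^k_x$ regularity, so conservation laws may be justified by approximation.
\end{proof}

We will use two refined Sobolev inequalities in the spirit of \cite{GMO}. Write $d_L(f):=L\sum_{M\ge L}\|f_M\|_2$, so that $\sum_Ld_L(f)^2\lesssim\|\nabla f\|_2^2$.

\begin{lemma}[Refined Sobolev inequalities]\label{L:Sobolev}
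For $f\in\dot H^1_x$,
$$
\|f_{>M}\|_3^3\lesssim\sum_{L>M}\frac{\|f_L\|_\infty}{L^2}\,d_L(f)^2,\qquad
\|f_{\le M}\|_4^2\lesssim\|\nabla f_{\le M}\|_2\sup_{L\le M}\frac{\|f_L\|_\infty}{L}.
$$
\end{lemma}

\begin{proof}
Expand the third or fourth power into dyadic pieces. Place the two highest frequencies in $L^2_x$ and the others in $L^\infty_x$. This gives the first inequality directly, and the second after an application of Schur's test.
\end{proof}

For a unit vector $\omega$, let $K_\omega(f):=K(f)-\|\omega\cdot\nabla A^{1/2}f\|_2^2$ denote the kinetic energy in the directions orthogonal to $\omega$. Transverse virial identities have been used before as a substitute for Galilean invariance; see \cite{Pausader}.

\begin{lemma}[Transverse coercivity]\label{L:coercive}
If $K(f)<K_*$, then $K(f)\le4E(f)$. In particular, the flow preserves \eqref{well}. If also $E(f)<E_*$, then for every unit vector $\omega$,
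\begin{equation}\label{transverse}
K_\omega(f)+3\int G(f)\,dx\ge\Bigl(1-\frac{E(f)}{E_*}\Bigr)K_\omega(f).
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\gamma>0$ and $f\ne0$. The sharp Sobolev inequality \cite{Talenti} states that $\|h\|_4^4\le\frac3{32\pi^2}\|\nabla h\|_2^4$. Taking $h=|A^{1/2}f|$ yields
\begin{equation}\label{Sob}
b:=-4\int G(f)\,dx\le K(f)^2/K_*.
\end{equation}
This gives $K(f)\le4E(f)$, and the invariance of \eqref{well} follows by continuity.

Write $K'=K(f)-K_\omega(f)$. Apply \eqref{Sob} after dilating $f$ in the direction $\omega$ only, and optimize the dilation. The result is
$$
b\le\tfrac43\,\nu(f)K_\omega(f),\qquad\text{where}\quad\nu(f):=\frac{4\sqrt{K'K_\omega(f)}}{\sqrt3\,K_*}.
$$
If $\nu(f)\le1$, it follows that
$$
E(f)\ge\tfrac12K'+\tfrac16K_\omega(f)\ge\sqrt{K'K_\omega(f)/3}=\nu(f)E_*,
$$
which proves \eqref{transverse}. If we had $\nu(f)>1$, the last display would apply to $\theta f$ with $\theta=\nu(f)^{-1/2}$, and give $E(\theta f)\ge E_*$. But $b\le K(f)$, so $E(\theta f)$ is non-decreasing for $0\le\theta\le1$. This contradicts $E(f)<E_*$.
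\end{proof}

The local conservation of momentum does not require gauge invariance.

\begin{lemma}[Momentum identity]\label{L:momentum}
Let $u$ be a solution, $v=A^{1/2}u$, and $X\in C_c^\infty(\R^4;\R^4)$. Then, summing over repeated indices,
$$
\frac d{dt}\int X_k\Im(\bar u_j\partial_ku_j)\,dx
=\int2\partial_lX_k\,\partial_kv\cdot\partial_lv-\tfrac12(\Delta\dv X)|v|^2+2(\dv X)G(u)\,dx.
$$
\end{lemma}

\begin{proof}
The quadratic terms are those of the free equation. The nonlinearity adds $F\cdot\partial_ku-u\cdot\partial_kF=\partial_k(2G-u\cdot F)$ to the time derivative of the momentum density, and $u\cdot F=4G$ by homogeneity.
\end{proof}

Finally, for $\kappa>0$ the function $\rho=(\kappa^2+|x|^2)^{1/2}$ on $\R^4$ satisfies
\begin{equation}\label{rho}
\nabla^2\rho=\frac1\rho\Bigl(\mathrm{Id}-\frac{x\otimes x}{\rho^2}\Bigr),\qquad
-\Delta^2\rho=\frac3{\rho^3}+\frac{6\kappa^2}{\rho^5}+\frac{15\kappa^4}{\rho^7}.
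\end{equation}

\section{Reduction to two scenarios}\label{S:reduction}

The existence of a minimal counterexample is standard \cite{KM,KV:focusing,Clay}. We recall the argument to show that it uses no symmetry of $G$.

\begin{proposition}[Existence of an almost periodic solution]\label{P:ap}
If Theorem~\ref{T:main} is false, then an almost periodic solution exists.
\end{proposition}

\begin{proof}
Let $E_c$ be the supremum of those $E$ for which all solutions that obey \eqref{well} and have energy at most $E$ are uniformly bounded in $L^6_{t,x}$. By Lemma~\ref{L:local}, failure of the theorem means that $0<E_c<E_*$.

Consider solutions $u_k$ obeying \eqref{well}, with $E(u_k)\to E_c$, whose $L^6_{t,x}$ norms diverge both on $t\ge0$ and on $t\le0$. Along a subsequence we have Keraani's decomposition \cite{Keraani},
$$
u_k(0)=\sum_{j\le J}g_k^je^{it_k^jA\Delta}\phi^j+r_k^J,\qquad
\lim_{J}\limsup_k\|e^{itA\Delta}r_k^J\|_{L^6_{t,x}}=0.
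$$
Here the $g_k^j$ are composed of translations and dilations, the parameters for different $j$ are asymptotically orthogonal, and $K$ and $E$ are asymptotically additive. For a system, each set of parameters is selected by applying the scalar inverse Strichartz inequality to one component, and the profile is the weak limit of the whole vector. The additivity of $\int G$ follows from the Br\'ezis--Lieb lemma when $t_k^j$ is bounded, and from $L^4_x$ decay otherwise. By Lemma~\ref{L:coercive}, every term has energy comparable to its squared $\dot H^1_x$ norm.

Unless there is just one profile and the remainder tends to zero in $\dot H^1_x$, each profile has limiting energy below $E_c$. The corresponding nonlinear profiles $v_k^j$ then have finite spacetime norms, square summable in $j$. We insert $\sum_jv_k^j+e^{itA\Delta}r_k^J$ into \eqref{nls}. The gradient of the error is a sum of cubic terms, which are estimated by their absolute values as in the scalar case. Terms with two different profiles are small by orthogonality. Terms with an undifferentiated remainder are small by H\"older's inequality. The terms $|v_k^j|^2|\nabla e^{itA\Delta}r_k^J|$ are small by local smoothing. Lemma~\ref{L:local} now bounds $u_k$ in $L^6_{t,x}$, a contradiction.

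So there is one profile and no remainder. The times $t_k^1$ stay bounded, since otherwise $u_k$ would be small in $L^6_{t,x}$ in one time direction. Thus $u_k(0)$ converges modulo translations and dilations. By stability, the limit generates a solution of energy $E_c$ with infinite norm in both directions. Applying the same argument to time translates of this solution shows that it is almost periodic.
\end{proof}

Note that $0\notin\cK$, because the energy is constant and positive on $\cK$. The next lemma is also familiar; see \cite[Section~5]{Clay}.

\begin{lemma}[Local constancy and reduced Duhamel formulas]\label{L:ap}
Let $u$ be almost periodic. There is $c\in(0,\frac12)$ such that for every $t_0\in I$, the interval $|t-t_0|\le cN(t_0)^{-2}$ lies in $I$. On this interval, the Strichartz norms of $\nabla u$ are $O(1)$, and
\begin{equation}\label{const}
N(t)\sim N(t_0),\qquad|x(t)-x(t_0)|\lesssim N(t_0)^{-1}.
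\end{equation}
Moreover, with the integrals converging weakly in $\dot H^1_x$,
\begin{equation}\label{Duhamel}
u(t)=i\int_t^{\sup I}e^{i(t-s)A\Delta}F(u(s))\,ds=-i\int_{\inf I}^te^{i(t-s)A\Delta}F(u(s))\,ds.
\end{equation}
\end{lemma}

\begin{proof}
Solutions with data in $\cK$ exist on a common interval $[-c,c]$ with uniform bounds. Their values form a compact set that omits zero. Translations and dilations with diverging parameters converge weakly to zero, and \eqref{const} follows.

For \eqref{Duhamel} we need $e^{-it_kA\Delta}u(t_k)\rightharpoonup0$ as $t_k$ tends to an endpoint of $I$. If $N(t_k)$ tends to zero or infinity, this follows from frequency localization. If $N(t_k)\sim1$, the endpoint is infinite, and we use the dispersive estimate.
\end{proof}

By \eqref{const}, we may take $N(t)$ and $x(t)$ to be measurable.

\begin{proof}[Proof of Theorem~\ref{T:enemies}]
Let $u$ be as in Proposition~\ref{P:ap}. Choose increasing times $t_k$, $k\in\Z$, that exhaust $I$ and satisfy $t_{k+1}-t_k\sim N_k^{-2}$, where $N_k=N(t_k)$. We arrange that \eqref{const} holds on each $[t_k,t_{k+1}]$.

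Suppose first that for every $L$ there is a $k$ such that $N_{k'}\ge N_k/2$ whenever $|k'-k|\le L$. Translate and rescale $u$ so that $(t_k,x(t_k),N_k)$ becomes $(0,0,1)$. Along a sequence $L\to\infty$, the data converge in $\cK$. Let $\tilde u$ be the maximal solution with the limiting data, and let $J\ni0$ be a compact subinterval of its lifespan. The rescaled solutions converge to $\tilde u$ in $C(J;\dot H^1_x)$. Hence their centers are bounded on $J$, and their frequency scales are bounded above and below there. So $J$ meets boundedly many of the rescaled intervals $[t_{k'},t_{k'+1}]$. For large $L$, the frequency scales on $J$ therefore have a lower bound that does not depend on $J$. Thus $\tilde u$ is almost periodic with $\inf N>0$, and a rescaling makes it a quasi-soliton.

In the opposite case there are a number $L$ and a sequence $k_0=0,k_1,k_2,\dots$ with $|k_{m+1}-k_m|\le L$ and $N_{k_{m+1}}<N_{k_m}/2$. The terms are distinct and the steps are bounded, so $k_m$ tends to $+\infty$ or to $-\infty$. We may assume the former, since $\bar u(-t)$ solves \eqref{nls} with $G(\bar z)$ in place of $G(z)$. For $k\ge0$, let $m(k)$ be the last index with $k_m\le k$. Then $N_k\sim N_{k_{m(k)}}$, and $m(k')-m(k)\ge(k'-k)/L-1$ for $k'\ge k$. Consequently,
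$$
N_{k'}\lesssim2^{-(k'-k)/L}N_k\qquad\text{for }0\le k\le k'.
$$
Summing geometric series, we find that $\sup I=\infty$, and that $N(t)\sim t^{-1/2}$ and $|x(t)|\lesssim t^{1/2}$ for large $t$. A subsequential limit of $\mu u(\mu^2t,\mu x)$ as $\mu\to\infty$ is then self-similar.
\end{proof}

\section{Long-time Strichartz estimates}\label{S:LTS}

We now show that self-similar solutions are smooth. For the mass-critical equation, a result of this type appears in \cite{KTV}. We use a recurrence in the frequency for the endpoint Strichartz norm, as in \cite{Dodson:mass,Visan}.

\begin{proposition}[Long-time Strichartz estimate]\label{P:LTS}
Let $u$ be self-similar. For all $m\ge1$ and $M\ge1$,
$$
\|\nabla u_{>M}\|_{L^\infty_tL^2_x\cap L^2_tL^4_x([1,\infty)\times\R^4)}\lesssim_mM^{-m}.
$$
\end{proposition}

\begin{proof}
For $k\ge0$, put $J_k=[2^k,2^{k+1}]$ and $N_k=2^{-k/2}$. Let $b_k(M)$ be the norm in the statement, taken over $J_k$. Then $b_k(M)\lesssim1$ and $b_k(8M)\lesssim b_k(M)$ for all $M\in2^\Z$.

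Write $h=u_{>M/8}$ and $l=u_{\le M/8}$. We have $P_{>M}F(l)=0$, and
\begin{equation}\label{pointwise}
|\nabla[F(u)-F(l)]|\lesssim|u|^2|\nabla h|+(|u|+|l|)|h||\nabla l|.
\end{equation}
By H\"older and Bernstein, on $J_k$ we have
$$
\|\nabla P_{>M}F(u)\|_{L^{3/2}_{t,x}}\lesssim\|u\|_{L^6_{t,x}}^2\|\nabla h\|_{L^3_{t,x}}\lesssim b_k(M/8).
$$
Using this with $M/8$ in place of $M$, we deduce from \eqref{smoothing} that
\begin{equation}\label{h local}
\|\nabla h\|_{L^2_{t,x}(J_k\times B(0,R))}\lesssim(R/M)^{1/2}b_k(M/64).
\end{equation}

Let $\eta>0$. By compactness, for $t\in J_k$ we have
$$
|u|^2\le V+C_\eta N_k^2\,\mathbf 1_{B(0,C_\eta/N_k)}\qquad\text{with}\quad\|V(t)\|_2\le\eta.
$$
Splitting $l$ at frequency $C_\eta N_k$, we also have
$$
\|\nabla l(t)\|_4\lesssim\eta M+C_\eta\min(N_k,M)\le M\bigl[\eta+C_\eta(N_k/M)^{1/2}\bigr].
$$
Inserting these bounds and \eqref{h local} into \eqref{pointwise} gives, on $J_k$,
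$$
\|\nabla P_{>M}F(u)\|_{L^2_tL^{4/3}_x}\lesssim\eta\|\nabla h\|_{L^2_tL^4_x}+C_\eta(N_k/M)^{1/2}b_k(M/64).
$$

Let $B_T(M)$ be the norm in the statement, taken over $[1,T]$ with $T$ dyadic. We square-sum in $k$, noting that $\sum N_k\lesssim1$, and apply the Strichartz inequality from time $T$. After renaming $\eta$, we obtain for all $M\in2^\Z$ that
\begin{equation}\label{recurrence}
B_T(M)\le C\|\nabla u_{>M}(T)\|_2+\eta B_T(\tfrac M{64})+C_\eta M^{-1/2}\min\bigl\{1,B_T(\tfrac M{64})\bigr\}.
\end{equation}
For fixed $T$, the function $B_T$ is bounded. Taking $\eta=1/16$ and iterating, we find
$$
B_T(M)\lesssim M^{-1/2}+\sum_{j\ge0}16^{-j}\|\nabla u_{>M/64^j}(T)\|_2.
$$
The sum vanishes as $T\to\infty$, because $N(T)\to0$. Thus $B_\infty(M)\lesssim M^{-1/2}$. We may now send $T\to\infty$ in \eqref{recurrence}, with $\eta$ arbitrary. This yields $B_\infty(M)\le2\eta B_\infty(M/64)$ for all sufficiently large $M$, and the proposition follows.
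\end{proof}

\section{The self-similar scenario}\label{S:ss}

Let $u$ be self-similar, and define
$$
w(s,y):=t^{1/2}u(t,t^{1/2}y),\qquad s=\log t.
$$
Every rescaling of $u$ is self-similar with the same set $\cK$. Hence any bound that we prove for $u(1)$ holds for $w(s)$, uniformly in $s\in\R$.

\begin{lemma}[Spatial decay]\label{L:Schwartz}
The set $\{w(s):s\in\R\}$ is bounded in the Schwartz space.
\end{lemma}

\begin{proof}
By \eqref{Duhamel} and the Strichartz inequality,
$$
\|u(t)\|_2\lesssim\|F(u)\|_{L^2_tL^{4/3}_x((0,t)\times\R^4)}\lesssim t^{1/2}.
$$
Together with Proposition~\ref{P:LTS}, this bounds $w$ in every $H^m_y$. Set
$$
\mu(R):=\sup_s\|w(s)\|_{L^2(|y|\ge R)},\qquad\eps(R):=\sup_s\|w(s)\|_{L^\infty(|y|\ge R)}^2.
$$
The functions $w(s)$ are precompact in $L^4_y$ and uniformly Lipschitz, so $\eps(R)\to0$ as $R\to\infty$. For $R\ge1$, interpolation gives $\|\nabla w(s)\|_{L^2(|y|\ge2R)}\lesssim_m\mu(R)^{1-1/m}$.

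Let $\chi=1-\varphi(x/2R)$. For $0<t\le1$, the equation implies
\begin{align*}
\frac d{dt}\|\chi u\|_2&\lesssim R^{-1}\|\nabla u\|_{L^2(|x|\ge2R)}+\|\chi F(u)\|_2\\
&\lesssim_mR^{-1}\mu(R)^{1-1/m}+t^{-1/2}\eps(R)\mu(R).
\end{align*}
We integrate over $(0,1]$ and use Young's inequality to get
$$
\mu(4R)\lesssim_m\bigl[R^{-1/2}+\eps(R)\bigr]\mu(R)+R^{-m/2}.
$$
Hence $\mu(R)\lesssim_mR^{-m/2}$ for every $m$. Interpolation with the $H^m_y$ bounds completes the proof.
\end{proof}

The function $w$ solves $iw_s-\frac i2(w+y\cdot\nabla w)+A\Delta w=F(w)$. A quadratic phase converts the drift into a repulsive harmonic potential, as in the study of self-similar profiles in \cite{MR}. Put
$$
g_j(s,y):=\frac{e^{-i|y|^2/8a_j}\,w_j(s,y)}{\cosh s},\qquad\mathcal P_a:=i\partial_s+a\Delta+\frac{|y|^2}{16a}.
$$
Since $w$ is bounded, a direct computation shows that
\begin{equation}\label{diff ineq}
|\mathcal P_{a_j}g_j|\lesssim|g|\qquad\text{on }\R\times\R^4.
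\end{equation}

\begin{theorem}[No self-similar solutions]\label{T:no ss}
The first scenario of Theorem~\ref{T:enemies} does not occur.
\end{theorem}

\begin{proof}
We prove a Carleman inequality by the commutator method; compare \cite{EKPV,FH}. For large $\tau$, let
$$
\phi(y):=h(\langle y\rangle),\qquad h(r):=\tau^4\log(1+\tau^{-3}r).
$$
The weight $e^\phi$ grows polynomially. So Lemma~\ref{L:Schwartz} justifies the integrations by parts below for $f=e^\phi g_j$ and $a=a_j$.

We split $e^\phi\mathcal P_ae^{-\phi}$ into its symmetric and skew-symmetric parts,
$$
\mathcal S=\mathcal P_a+a|\nabla\phi|^2,\qquad\mathcal Q=-a(2\nabla\phi\cdot\nabla+\Delta\phi).
$$
With norms in $L^2(\R\times\R^4)$, we have $\|(\mathcal S+\mathcal Q)f\|^2\ge\|\mathcal Qf\|^2+\langle[\mathcal S,\mathcal Q]f,f\rangle$. The last term equals
\begin{equation}\label{commutator}
\iint4a^2\nabla^2\phi(\nabla f,\nabla\bar f)+\Bigl[4a^2\nabla^2\phi(\nabla\phi,\nabla\phi)-a^2\Delta^2\phi+\tfrac14y\cdot\nabla\phi\Bigr]|f|^2\,dy\,ds.
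\end{equation}

Observe that $0<h'\le\tau$ and $h''=-\tau^{-4}(h')^2$. The derivatives of $h$ of orders two to four are $O(\tau^{-2})$. By \eqref{rho}, it follows that
\begin{gather*}
\nabla^2\phi\ge-\tau^{-4}\nabla\phi\otimes\nabla\phi,\qquad|\nabla\phi|+|\Delta\phi|\lesssim\tau,\\
-\Delta^2\phi\ge3h'\langle y\rangle^{-3}-C,\qquad y\cdot\nabla\phi=h'|y|^2/\langle y\rangle.
\end{gather*}
The first term in \eqref{commutator} is therefore at least
$$
-4a^2\tau^{-4}\|\nabla\phi\cdot\nabla f\|^2\ge-2\tau^{-4}\|\mathcal Qf\|^2-C\|f\|^2.
$$
The bracket is at least $c\langle y\rangle h'-C$, and $rh'(r)\ge\tau/2$ for $r\ge1$. For large $\tau$ we conclude that
$$
\tau\|e^\phi g_j\|^2\lesssim\|e^\phi\mathcal P_{a_j}g_j\|^2.
$$
Summing in $j$ and using \eqref{diff ineq}, we get $\tau\|e^\phi g\|^2\lesssim\|e^\phi g\|^2<\infty$, with a constant independent of $\tau$. Hence $g=0$, contrary to $u\ne0$.
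\end{proof}

\section{The quasi-soliton scenario}\label{S:qs}

Throughout this section, $u$ is almost periodic with $N(t)\ge1$ on $I$. We put $\lambda(t)=1/N(t)$, and extend $u$ and $\lambda$ by zero outside $I$. For $T>0$, define
$$
\|f\|_{(T)}:=\sup_{|J|\ge T}\Bigl(\frac1{|J|}\int_J|f(t)|^{3/2}\,dt\Bigr)^{2/3},\qquad\sigma(T):=\|\lambda\|_{(T)},
$$
where $J$ ranges over bounded intervals in $\R$. For $T\ge2$, let
$$
m(T):=1+\int_1^T\sigma(\tau)^2\,\frac{d\tau}\tau.
$$
The function $\sigma$ is non-increasing and at most one. Therefore
\begin{equation}\label{m basic}
\sigma(T)^2\log T\le m(T)\le1+\log T\qquad\text{and}\qquad m(T^2)\le2m(T).
\end{equation}

\subsection{Control of the low frequencies}

Dodson \cite{Dodson:4d}, building on \cite{KV:focusing}, showed that scalar quasi-solitons are bounded in $L^3_x$ and that their mass diverges at most logarithmically. We need versions of these facts that improve when $\lambda$ is small on average, and that apply to several balls at once.

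\begin{lemma}[Averaged $L^3_x$ bound]\label{L:L3}
For every bounded interval $J$,
$$
\int_J\|u(t)\|_3^3\,dt\lesssim|J|\,\sigma(|J|).
$$
\end{lemma}

\begin{proof}
Set
$$
\beta_L(t):=L^{-2}\|u_L(t)\|_\infty,\qquad\beta_M^*(t):=\sup_L\min(1,L/M)\,\beta_L(t).
$$
By Bernstein's inequality, $\beta_L\lesssim L^{-1}$ and $\beta_M^*\lesssim M^{-1}$. We claim that for every $\eta>0$,
\begin{equation}\label{F L1}
\|P_MF(u(t))\|_1\lesssim\eta\beta_M^*(t)+C_\eta\lambda(t).
\end{equation}
Since $P_MF(u_{\le M/16})=0$, the left-hand side is bounded by a multiple of
\begin{equation}\label{two terms}
\|u_{\le M/16}\|_4^2\,\|u_{>M/16}\|_2+\|u_{>M/16}\|_3^3.
\end{equation}
By compactness, there is $c_\eta>0$ such that $\sum_{L\le c_\eta N(t)}d_L(u(t))^2\le\eta^2$. The quantity \eqref{two terms} is always $O(M^{-1})$, which proves \eqref{F L1} when $M\ge c_\eta N(t)$. For smaller $M$ we use Lemma~\ref{L:Sobolev}. The first term in \eqref{two terms} is then $O(\eta\beta_M^*)$. In the second, the frequencies $L\le c_\eta N(t)$ contribute $O(\eta^2\beta_M^*)$, and the others contribute $O(\lambda/c_\eta)$. This proves the claim.

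By \eqref{Duhamel} and the dispersive estimate,
$$
\beta_M(t)\lesssim\int_0^\infty\frac{M^2}{\langle M^2s\rangle^2}\,\|P_MF(u(t+s))\|_1\,ds.
$$
For any $\eps>0$ we have $\min(1,M/\eps)\beta_M^*\le\beta_\eps^*$. Hence
$$
\beta_\eps^*\lesssim\mathcal M\bigl(\eta\beta_\eps^*+C_\eta\lambda\bigr),
$$
where $\mathcal M$ is the Hardy--Littlewood maximal operator in time. This operator is bounded in the norm $\|\cdot\|_{(T)}$, uniformly in $T$. Indeed, on an interval $J$ with $|J|\ge T$, the maximal theorem controls $\mathcal M(f\mathbf 1_{3J})$, and the remaining part of $f$ contributes $O(\|f\|_{(T)})$ pointwise.

As $\beta_\eps^*$ is bounded, we may choose $\eta$ small and conclude that $\|\beta_\eps^*\|_{(T)}\lesssim\sigma(T)$. Now let $\eps\to0$, and note that $\|u\|_3^3\lesssim\sup_L\beta_L$ by Lemma~\ref{L:Sobolev}.
\end{proof}

The next proof uses the double Duhamel trick of \cite{CKSTT}, localized by Gaussians as in \cite{KV:3d}.

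\begin{lemma}[Mass on a union of balls]\label{L:mass}
Let $T\ge2$, and let $\Omega$ be a union of $k$ balls of radius $4T$. Then for all $t$,
$$
\int_\Omega|u(t,x)|^2\,dx\lesssim m(T)\Bigl(1+\frac k{\log T}\Bigr).
$$
\end{lemma}

\begin{proof}
Let $\{x_i\}$ be a maximal $T$-separated subset of the centers, and put $\chi(x)=\sum_ie^{-|x-x_i|^2/T^2}$. Then $\chi\gtrsim1$ on $\Omega$, and $\int\chi\lesssim kT^4$. The formula for the evolution of a Gaussian shows that $\|e^{i\theta\Delta}\chi\|_\infty\lesssim1$ for $|\theta|\lesssim T^2$.

For $s,s'>0$, completing the square shows that the kernel of $e^{is\Delta}\chi e^{is'\Delta}$ at $(x,x')$ has modulus
$$
\frac1{16\pi^2(s+s')^2}\,\Bigl|\bigl(e^{i\theta\Delta}\chi\bigr)\Bigl(\frac{s'x+sx'}{s+s'}\Bigr)\Bigr|,\qquad\theta=\frac{ss'}{s+s'}.
$$
Using Bernstein's inequality instead when $s+s'\le1$, we obtain
\begin{equation}\label{kernel}
\bigl\|P_{\le1}e^{isA\Delta}\chi e^{is'A\Delta}P_{\le1}\bigr\|_{L^1\to L^\infty}\lesssim\langle s+s'\rangle^{-2}\qquad\text{for }0<s,s'\le T^2.
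\end{equation}

Since $\|u_{>1}\|_2\lesssim1$, it suffices to treat $u_{\le1}$. Use the two formulas in \eqref{Duhamel} to write $u_{\le1}(t)=f_++r_+=f_-+r_-$, where $f_\pm$ come from the times within $T^2$ of $t$. By \eqref{kernel}, Lemma~\ref{L:L3}, and a dyadic decomposition of $\max(s,s')$,
$$
|\langle f_+,\chi f_-\rangle|\lesssim\int_0^{T^2}\!\!\int_0^{T^2}\frac{\|u(t+s)\|_3^3\,\|u(t-s')\|_3^3}{\langle s+s'\rangle^2}\,ds\,ds'\lesssim m(T^2).
$$
Similarly, the dispersive estimate gives $\|r_\pm\|_\infty\lesssim T^{-2}\sigma(T)$. Thus $\|r_\pm\|_{L^2(\chi)}^2\lesssim k\sigma(T)^2$. Finally, $f_+-f_-=r_--r_+$, and so
$$
\|f_+\|_{L^2(\chi)}^2\le\|r_+-r_-\|_{L^2(\chi)}^2+2|\langle f_+,\chi f_-\rangle|.
$$
The lemma now follows from \eqref{m basic}.
\end{proof}

\subsection{A Morawetz inequality}

It is important that the error in the next estimate involves only the energy near the center $z$.

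\begin{proposition}[Localized Morawetz inequality]\label{P:Mor}
There is $R_1>0$ with the following property. Let $J=[t_1,t_2]$ have length at least one, let $t_0\in J\cap I$, and put $z=x(t_0)$. Then for all $R\ge R_1$,
\begin{equation}\label{Mor}
\lambda(t_0)+\int_{J\cap I}\frac{\mathbf 1_{|x(t)-z|\le R}}{1+|x(t)-z|}\,dt
\lesssim\sum_{l=1}^2\int_{B(z,2R)}|u(t_l)||\nabla u(t_l)|\,dx+\int_J\mathcal E(t)\,dt,
\end{equation}
where
$$
\mathcal E(t):=\frac1R\int_{B(z,4R)}|\nabla u|^2+|u|^4+R^{-2}|u|^2\,dx.
$$
\end{proposition}

\begin{proof}
Write $v=A^{1/2}u$. For a symmetric matrix $H$, put
$$
V_H:=H_{kl}\,\partial_kv\cdot\partial_lv+(\tr H)\,G(u).
$$
By compactness, $K_\omega(u(t))$ is bounded below, uniformly in $\omega$ and $t$. The identity matrix is one third of the sum of four projections of the form $\mathrm{Id}-\omega\otimes\omega$. Hence Lemma~\ref{L:coercive} provides $c_0>0$ such that
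\begin{equation}\label{VH}
\int_{\R^4}V_H\,dx\ge c_0\qquad\text{for all constant }H=\mathrm{Id}-\xi\otimes\xi\text{ with }|\xi|\le1.
\end{equation}

We begin by choosing the weight. Let $\eta>0$ be small, and choose $r_0\ge1$ so that for all $t\in I$,
\begin{equation}\label{outside}
\int_{|x-x(t)|\ge r_0\lambda(t)/2}|\nabla u|^2+|u|^4\,dx\le\eta^4.
\end{equation}
Put $R_0=2r_0/\eta$ and
$$
\kappa:=\sup_{t\in J\cap I}\bigl(R_0\lambda(t)-|x(t)-z|\bigr),\qquad\rho(x):=\bigl(\kappa^2+|x-z|^2\bigr)^{1/2}.
$$
Then $R_0\lambda(t_0)\le\kappa\le R_0$. Moreover, for $t\in J\cap I$ the ball $B_t:=B(x(t),r_0\lambda(t))$ has radius at most $\eta\rho(x(t))$.

Let $R\ge R_0$ and $\psi=\varphi((x-z)/R)$, and set $H(x)=\rho\nabla^2\rho$. Denote by $Z(t)$ the integral that is differentiated in Lemma~\ref{L:momentum}, with $X=\psi\nabla\rho$. By \eqref{rho},
\begin{equation}\label{Z'}
Z'(t)\ge\int\psi\Bigl[\frac{2V_{H(x)}}\rho+\frac{3|v|^2}{2\rho^3}\Bigr]\,dx-C\mathcal E(t).
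\end{equation}

Next we show that the potential energy outside $B_t$ is harmless:
\begin{equation}\label{exterior}
\int_{\R^4\setminus B_t}\psi\,\frac{|u|^4}\rho\,dx\lesssim\eta^2\int\psi\Bigl[\frac{H_{kl}\,\partial_kv\cdot\partial_lv}\rho+\frac{|v|^2}{\rho^3}\Bigr]\,dx.
\end{equation}
Let $S_r$ be the sphere of radius $r$ about $z$. Integration along rays gives the trace inequality $\|f\|_{L^3(S_r)}\lesssim\|\nabla f\|_2$. We apply it to $u$, cut off smoothly on $B_t$. By \eqref{outside}, this yields $\|u\|_{L^3(S_r\setminus B_t)}\lesssim\eta$. H\"older's inequality and Sobolev embedding on the three-sphere then give
$$
\int_{S_r\setminus B_t}|u|^4\le\|u\|_{L^3(S_r\setminus B_t)}^2\|u\|_{L^6(S_r)}^2\lesssim\eta^2\int_{S_r}|\nabla_{\mathrm{tan}}u|^2+r^{-2}|u|^2.
$$
Since $H(x)$ dominates the tangential projection, this handles the region $r\ge\kappa$. On $B(z,\kappa)$ we have $\psi=1$, $\rho\sim\kappa$, and $H\ge\frac12\mathrm{Id}$. There, \eqref{outside} and Sobolev embedding on the ball suffice. This proves \eqref{exterior}.

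For small $\eta$, the right-hand side of \eqref{exterior} is absorbed by the positive terms in \eqref{Z'}, apart from the gradient term over $B_t$. That term is $O(\eta^2/\rho(x(t)))$. On $B_t$, the matrix $\psi H/\rho$ differs from its value at $x(t)$ by $O(\eta/\rho(x(t)))$. Both errors vanish unless $B_t$ meets the support of $\psi$. Freezing the coefficients on $B_t$ and using \eqref{VH} and \eqref{outside}, we arrive at
$$
Z'(t)\ge\frac{2c_0\psi(x(t))-C\eta\,\mathbf 1_{B_t\cap\operatorname{supp}\psi\ne\emptyset}}{\rho(x(t))}-C\mathcal E(t).
$$
Suppose that $|x(t)-z|>R$ and that $B_t$ meets the support of $\psi$. Then $B_t\subset B(z,4R)$, so $\mathcal E(t)\gtrsim1/R\ge1/\rho(x(t))$. Fixing $\eta$ small, we obtain in all cases
\begin{equation}\label{Z' final}
Z'(t)\ge c_0\,\frac{\mathbf 1_{|x(t)-z|\le R}}{\rho(x(t))}-C\mathcal E(t).
\end{equation}

We integrate this over $J\cap I$. At a finite endpoint of $I$ we have $N(t)\to\infty$, so $u(t)\to0$ in $L^2_{\mathrm{loc}}$ and $Z(t)\to0$. Since $\kappa\le R_0$, we obtain the required bound for the integral in \eqref{Mor}.

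It remains to bound $\lambda(t_0)$. Choose $t_*\in J\cap I$ with $R_0\lambda(t_*)-|x(t_*)-z|\ge\kappa/2$. Then $\lambda(t_*)\ge\lambda(t_0)/2$ and $\rho(x(t_*))\le2R_0\lambda(t_*)$. By \eqref{const}, we have $\rho(x(t))\lesssim\lambda(t_*)\le1$ on a subinterval of $J\cap I$ of length $c\lambda(t_*)^2$. If $R_1$ is large enough, the first term on the right of \eqref{Z' final} contributes at least a multiple of $\lambda(t_*)$ on this subinterval.
\end{proof}

\subsection{The Morawetz inequality at many centers}

If $x(t)$ were Lipschitz on $\R$, the integral in \eqref{Mor} would be at least a multiple of $\log T$ when $|J|=R=T$. By Lemma~\ref{L:mass}, the right-hand side is only $O(\sqrt{\log T})$. The next proposition recovers this logarithm with no assumption on $x(t)$.

\begin{proposition}[Decay of the average width]\label{P:decay}
For every interval $J_0$ of length $T\ge2$,
$$
\frac1T\int_{J_0}\lambda(t)\,dt\lesssim\frac{m(T)^{1/2}}{\log T}.
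$$
\end{proposition}

\begin{proof}
Denote the left-hand side by $\delta$, and put $\Lambda=m(T)^{1/2}$ and $\ell=\log T$. We may assume that $T$ is large and that $\delta\ge\Lambda/\ell$. Define
$$
S:=\{t\in J_0:\lambda(t)\ge\delta/2\},\qquad d\mu:=\mathbf 1_S\,\lambda(t)\,dt.
$$
Then $\delta T/2\le\mu(J_0)\le\delta T$.

Fix a dyadic $R\in[T^{1/4},T^{1/2}]$. Divide $J_0$ into intervals $J$ with $\Lambda R\le|J|\le2\Lambda R$, and tile $\R^4$ by cubes $Q$ of side $R$. Consider one such $J$. Call $Q$ \emph{visited} if the set
$$
S_Q:=\{t\in S\cap J:x(t)\in Q\}
$$
is non-empty. In that case, choose $t_Q\in S_Q$ with $\lambda(t_Q)\ge\frac12\sup_{S_Q}\lambda$. We claim that
\begin{equation}\label{few}
\sum_{Q\text{ visited}}\lambda(t_Q)\lesssim\Lambda.
\end{equation}

To see this, take any $k\le R$ visited cubes, and let $\Sigma$ be the sum of $\lambda(t_Q)$ over them. Note that
\begin{equation}\label{k bound}
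k\le2\Sigma/\delta\le2\Sigma\ell/\Lambda.
\end{equation}
Apply \eqref{Mor} on $J$ with each center $x(t_Q)$, and add the results. The balls $B(x(t_Q),4R)$ have bounded overlap. By Lemma~\ref{L:mass}, the mass on their union is $O(\Lambda^2(1+k/\ell))$ at all times. This is $O(R^2)$, because $\Lambda^2\lesssim\ell$ and $k\le R$. Hence the errors $\mathcal E(t)$ add up to $O(1/R)$. By Cauchy--Schwarz and \eqref{k bound},
$$
\Sigma\lesssim\Lambda(1+k/\ell)^{1/2}+|J|/R\lesssim\Lambda+(\Lambda\Sigma)^{1/2}.
$$
Thus $\Sigma\lesssim\Lambda$. Now \eqref{k bound} gives $k\lesssim\ell$, which is much smaller than $R$. So fewer than $R$ cubes are visited in total, and \eqref{few} follows.

Since $\mu(S_Q)\le2\lambda(t_Q)|S_Q|$, Cauchy--Schwarz and \eqref{few} yield
$$
\sum_Q\mu(S_Q)|S_Q|\ge\sum_Q\frac{\mu(S_Q)^2}{2\lambda(t_Q)}\gtrsim\frac{\mu(J)^2}\Lambda.
$$
There are at most $T/(\Lambda R)$ intervals $J$, and each cube has diameter $2R$. Summing over $J$ and using Cauchy--Schwarz again, we get
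$$
\int\bigl|\{t\in J_0\cap I:|x(t)-x(s)|\le2R\}\bigr|\,d\mu(s)\gtrsim\frac RT\,\mu(J_0)^2\gtrsim\delta^2TR.
$$
Now divide by $R$ and sum over its dyadic values, of which there are $\sim\ell$. This gives
$$
\ell\delta^2T\lesssim\int\!\!\int_{J_0\cap I}\frac{\mathbf 1_{|x(t)-x(s)|\le T}}{1+|x(t)-x(s)|}\,dt\,d\mu(s).
$$
The inner integral is $O(\Lambda)$, by \eqref{Mor} on $J_0$ with radius $T$ and Lemma~\ref{L:mass} with $k=1$. Therefore $\ell\delta^2T\lesssim\Lambda\delta T$, as required.
\end{proof}

\begin{theorem}[No quasi-solitons]\label{T:no qs}
The second scenario of Theorem~\ref{T:enemies} does not occur.
\end{theorem}

\begin{proof}
Any interval of length at least $T$ can be covered by intervals of length $T$ whose total length is at most twice its own. Since $\lambda\le1$, Proposition~\ref{P:decay} implies
$$
\sigma(T)^2\lesssim m(T)^{2/3}(\log T)^{-4/3}.
$$
We use this twice. The bound $m(T)\lesssim\log T$ gives $\sigma(T)^2\lesssim(\log T)^{-2/3}$, and hence $m(T)\lesssim(\log T)^{1/3}$. This in turn gives
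$$
\sigma(T)^2\lesssim(\log T)^{-10/9}.
$$
Consequently $m$ is bounded, and Lemma~\ref{L:mass} shows that $\sup_t\|u(t)\|_2<\infty$.

Given $\eta>0$, the $L^2_x$ norm of $\nabla u(t)$ is at most $\eta$ outside a ball of radius $C_\eta\lambda(t)$. We use the mass bound outside this ball and the $L^4_x$ bound inside it to obtain
$$
\int_{\R^4}|u(t)||\nabla u(t)|\,dx\lesssim\eta+C_\eta\lambda(t).
$$
Since $\sigma(T)\to0$, there are times $t_k^\pm\to\pm\infty$ with $\lambda(t_k^\pm)\to0$. Fix $t_0\in I$, apply \eqref{Mor} on $[t_k^-,t_k^+]$, and let $R\to\infty$. By Hardy's inequality, $\mathcal E(t)\lesssim1/R$. We are left with
$$
\lambda(t_0)\lesssim\eta+C_\eta\bigl[\lambda(t_k^-)+\lambda(t_k^+)\bigr].
$$
Sending $k\to\infty$ and then $\eta\to0$ gives $\lambda(t_0)=0$, which is absurd.
\end{proof}

Theorems~\ref{T:enemies}, \ref{T:no ss}, and \ref{T:no qs} together prove Theorem~\ref{T:main}.

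\begin{proof}[Proof of Corollary~\ref{C:bq}]
The extra term $\Re u$ does not affect local existence, continuous dependence, or the $L^6_{t,x}$ criterion for continuation past a finite time. The condition $q\in L^2_x$ persists because $q_t\in\dot H^{-1}_x$, and $E(u)+\frac12\|q\|_2^2$ is conserved. By Lemma~\ref{L:coercive}, $u(t)$ remains bounded in $\dot H^1_x$ and obeys \eqref{well}, with energy at most a fixed number below $E_*$.

On an interval of length $\tau$, the term $\Re u$ is thus $O(\tau)$ in $L^1_t\dot H^1_x$. Using Lemma~\ref{L:local}, we compare $u$ with the solution of \eqref{nls} that agrees with it at the start of the interval. Theorem~\ref{T:main} then bounds $u$ in $L^6_{t,x}$ on every subinterval of its lifespan of a fixed small length. Hence $u$ is global.
\end{proof}

\end{document}
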